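\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}

\begin{document}

\title[QUE down to the Planck Scale]{Quantum Unique Ergodicity down to the Planck Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract:} We prove that on a compact arithmetic surface of squarefree level, every Hecke eigenfunction of large frequency $T$ equidistributes at all scales larger than $T^\epsilon$ wavelengths, in the sense of almost every ball. The result is unconditional, and covers Maass forms, holomorphic forms and spherical harmonics. The proof studies the entropy of the local Gram matrices of Hecke translates, and uses neither measure rigidity nor triple product $L$-functions.
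\medskip

\section{Introduction}

The aim of this paper is to show that arithmetic Quantum Unique Ergodicity continues to hold at essentially every scale at which it can be expected.

Let $D$ be a quaternion division algebra over $\mathbb{Q}$, and $\mathcal{O}$ an Eichler order of squarefree level, for instance a maximal order. Call an odd prime {\bf good} if it divides neither the discriminant of $D$ nor the level. If $D$ splits over $\mathbb{R}$, let $M=\Gamma\backslash\mathbb{H}$, where $\Gamma$ is the group of norm one units of $\mathcal{O}$. If $D$ is definite, let $M$ be the corresponding finite union of quotients of the round sphere, one for each ideal class; the Hurwitz order gives $M=\mathcal{O}^\times\backslash S^2$. We give $M$ volume $1$.

By a {\bf Hecke form} we mean an $L^2$-normalized eigenfunction $\phi$ of the Hecke operators at all good primes, of one of two types:
\begin{itemize}
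\item[(L)] $\phi$ is a Laplace eigenfunction on $M$ of eigenvalue $T^2$. Its Planck scale is $\hbar=T^{-1}$.
\item[(H)] $M$ is hyperbolic and $\phi=(\operatorname{Im}z)^{T/2}f(z)$, with $f$ holomorphic of even weight $T$. Its Planck scale is $\hbar=T^{-1/2}$.
\end{itemize}

\begin{Theorem}\label{main}
There is an absolute constant $c_0>0$ with the following property. Let $\epsilon>0$, and let $\phi$ be a Hecke form with $T$ large. Then for every $b:M\to[-1,1]$ with Lipschitz constant at most $(\hbar T^{\epsilon})^{-1}$,
$$\left|\int_M b\,|\phi|^2-\int_M b\right|\lesssim_{M,\epsilon}(\log\log T)^{-c_0}.$$
\end{Theorem}

The point of Theorem~\ref{main} is that $b$ may depend on $\phi$ and oscillate almost as fast as $\phi$ does. Write $\operatorname{Av}_r$ for averaging over balls of radius $r$ in the universal cover. Since $\operatorname{Av}_r$ is self-adjoint and maps bounded functions to $O(1/r)$-Lipschitz functions, we obtain the following.

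\begin{Corollary}\label{balls}
For every Hecke form and every radius $\hbar T^\epsilon\leq r\leq 1$,
$$\int_M\left|\operatorname{Av}_r|\phi|^2-1\right|\lesssim_{M,\epsilon}(\log\log T)^{-c_0}.$$
In particular, outside a set of centers of volume $o(1)$, every ball of radius $r$ receives $1+o(1)$ times its share of the mass.
\end{Corollary}

For a fixed $b$ and Maass forms, the convergence in Theorem~\ref{main} is the theorem of Lindenstrauss \cite{Lin}, for which Brooks and Lindenstrauss \cite{BL1,BL2} showed that one Hecke operator is enough. For a fixed $b$ in the other two cases, it is the statement conjectured on the sphere by B\"ocherer, Sarnak and Schulze-Pillot \cite{BSS}, and the compact analogue, studied in \cite{Nel,Cre}, of the theorem of Holowinsky and Soundararajan \cite{HS}. We do not assume any of these.

Results on shrinking sets have mostly relied on the generalized Lindel\"of hypothesis. Under it, Young \cite{You} treated all balls of radius $T^{-1/3+\epsilon}$ on the modular surface, and Humphries \cite{Hum} treated almost all balls of radius $T^{-1+\epsilon}$. Sanchez Garza \cite{SG} recently proved the corresponding statements on the sphere, under the same hypothesis. Unconditionally, the Planck scale was reached for dihedral forms by Humphries and Khan \cite{HK}, and logarithmic scales were reached for holomorphic forms on the modular surface in \cite{LMR}. Corollary~\ref{balls} gives the full range of \cite{Hum,SG} for every form, with no hypothesis, though with a far weaker rate. Our method does not treat all balls simultaneously, and we do not consider non-compact surfaces.

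Along the way we prove a delocalization estimate. On the modular surface, statements of this strength for Maass forms follow from the $L^4$ bound of Ki \cite{Ki}, which relies on Fourier expansions.

\begin{Theorem}\label{deloc}
For every $\epsilon>0$ there is $c>0$ such that every Hecke form has mass $O((\log T)^{-c})$ on every set of volume at most $T^{-\epsilon}$. In particular $\|\phi\|_1\gtrsim_\epsilon T^{-\epsilon}$.
\end{Theorem}

Theorem~\ref{main} is proved by studying the Gram matrix $G(x)$ of a family of Hecke translates of $\phi$, restricted to a small neighborhood of $x$. At a prime $p$ there is one linear relation among $p+2$ translates. We show in \S\ref{proof} that because of this relation, adding $p$ to the family multiplies any deviation of $G$ from the identity by at least $1+c/p$, as measured by a logarithmic determinant. This quantity is bounded and $\sum 1/p$ diverges, so the initial deviation must be small. The argument requires $G$ to have little trace on its large eigenvalues, which is proved in \S\ref{gramsec} and \S\ref{bootsec}.

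Several ideas come from earlier work. Amplifying a truncated eigenfunction is the method of \cite{BoL,BL1}. Playing a bounded entropy against $\sum 1/p$ is modeled on Tao's entropy decrement argument \cite{Tao}, and entropy inequalities for eigenfunctions on the stars of a tree appear in \cite{BS}. The use of many primes in \S\ref{bootsec} follows the pattern of \cite{Sou}. The decomposition into scales in \S\ref{delocsec} is in the spirit of \cite{HoS}, and the spectral localization of products in \S\ref{gramsec} is in the spirit of \cite{BR}.

\section{The Averaging Lemma}

Throughout, $T$ is large. Implied constants, and constants $c>0$, may depend on $M$ and on the fixed parameters $\epsilon,\kappa$.

Let $\mathbb{G}=D^\times/\mathbb{Q}^\times$ and $\cX=\mathbb{G}(\mathbb{Q})\backslash\mathbb{G}(\mathbb{A})$. Let $K_f=\prod K_p$ be the image of $\widehat{\mathcal{O}}^\times$, and $X=\cX/K_f$. Both spaces carry their probability measures. Let $G_\infty$ be the identity component of $\mathbb{G}(\mathbb{R})$ and $K=SO(2)$, so that $M=X/K$.

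Let $Y_0$ generate $K$, with characters $e^{im\alpha}$, and let $Y_1,Y_2$ be orthonormal horizontal vectors. We give $G_\infty$ the left invariant metric with orthonormal frame $Y_0,Y_1,Y_2$, which is also right $K$-invariant. With $\varkappa=\pm1$ the curvature of $M$, the Casimir operator $-(Y_1^2+Y_2^2+\varkappa Y_0^2)$ acts on an automorphic representation $\sigma$ by a scalar $\Lambda_\sigma$. Hence the components $\psi_\sigma$ of a function $\psi$ satisfy
\begin{equation}\label{sob}
\sum_\sigma|\Lambda_\sigma|\,\|\psi_\sigma\|^2\leq\|\nabla\psi\|^2 .
\end{equation}

For good $p$, let $S_p$ and $S_{p^2}$ be the spheres of radius $1$ and $2$ in the tree $\mathbb{G}(\mathbb{Q}_p)/K_p$. Put $T_p\psi(x)=p^{-1/2}\sum_{a\in S_p}\psi(xa)$. The normalized Hecke operators $T_n$, such as $T_{p^2}=T_p^2-1$, are self-adjoint, and are combinations of translations with non-negative coefficients.

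Let $\Pi_0$ be the projection of $L^2(\cX)$ onto the one-dimensional representations. It is a conditional expectation, so it preserves positivity, also for matrix valued functions. On $X$ its image consists of the constants. Every other $\sigma$ has a cuspidal Jacquet--Langlands transfer, and its Hecke eigenvalues satisfy $|\lambda_\sigma(p)|\leq2p^\theta$ with $\theta=7/64$ \cite{KS}.

By strong multiplicity one, $\phi$ generates an irreducible representation $\pi$, with Hecke eigenvalues $\lambda_p$. At each prime its transfer is unramified or an unramified twist of the Steinberg representation. So $\pi$ has no non-trivial self-twist, and
\begin{equation}\label{schur}
\Pi_0(v\,\overline{v'})=\langle v,v'\rangle\qquad(v,v'\in\pi).
\end{equation}

Fix a smooth $W\geq0$ supported in $[1/2,1]$, of integral $1$. For large $y$ put
$$\cT_y=\sum_{q\text{ prime}}w_q\,(T_q+T_{q^2}),\qquad w_q=\frac{\log q}{q\log y}\,W\!\left(\frac{\log q}{\log y}\right),$$
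so that $\sum w_q\geq1/2$. The eigenvalue $\ft_\sigma$ of $\cT_y$ on $\sigma$ is $O(y)$ when $\sigma$ is one-dimensional. Since $|\lambda|+|\lambda^2-1|\geq1$ for real $\lambda$, a Hilbert space valued eigenfunction $\Psi$ of the $T_q$ satisfies, pointwise,
\begin{equation}\label{sub}
\cT_y|\Psi|\geq\tfrac12|\Psi|.
\end{equation}

Let $\cP$ be a set of good primes up to $\sqrt{\log T}$. Let $\mathfrak{F}(\cP)$ be the set of infinite-dimensional $\sigma$ with a vector fixed by the principal congruence subgroup of $K_f$ of level $\prod_{p\in\cP}p^2$. Call an $L$-function {\bf $\vartheta$-bad} if it has a zero with $\operatorname{Re}s>1-\vartheta$ and $|\operatorname{Im}s|\leq\log T$. Call $\cP$ {\bf $\vartheta$-admissible} if no quadratic Dirichlet character that is unramified at the good primes outside $\cP$ is $\vartheta$-bad.

\begin{Lemma}\label{avg}
Let $\exp((\log\log T)^3)\leq y\leq T$ and $0<\vartheta<1/10$, and let $\cP$ be $\vartheta$-admissible. Every $\sigma\in\mathfrak{F}(\cP)$ satisfies
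$$|\ft_\sigma|\lesssim\frac{\log(T+|\Lambda_\sigma|)}{\log y}.$$
Those with $|\Lambda_\sigma|\leq T^{10}$ satisfy
$$|\ft_\sigma|\lesssim\frac{\log T}{\log y}\,y^{-\vartheta/2}+(\log T)^{-20},$$
apart from $O(2^{|\cP|}T^{C\vartheta})$ {\bf exceptional} representations, where $C$ is absolute.
\end{Lemma}

\begin{proof}
We use two results on cuspidal representations $\varpi$ of $GL_n$, $n\leq3$, with analytic conductor $C(\varpi)$.
\begin{itemize}
\item For $r>0$, the function $L(s,\varpi)$ has $O(1+r\log(C(\varpi)(2+r)))$ non-trivial zeros within distance $r$ of $1$ \cite[\S3]{ST}.
\item The total number of zeros with $\operatorname{Re}s>1-\vartheta$ and $|\operatorname{Im}s|\leq U$, over all $\varpi$ with $C(\varpi)\leq Q$, is
\begin{equation}\label{density}
O\big((QU)^{C\vartheta}\big)
\end{equation}
with absolute constants \cite[Theorem 1.2]{TZ}.
\end{itemize}

Identify $\sigma$ with its transfer. Then $\ft_\sigma=\sum w_q(\lambda_\sigma(q)+\lambda_{\Ad\sigma}(q))$. By \cite{GJ}, $\Ad\sigma$ is cuspidal, or is the sum of a cuspidal representation of $GL_2$ and its quadratic central character, or is a sum of three non-trivial quadratic characters. These characters are not bad, by admissibility.

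Let $\varpi$ be $\sigma$ or a constituent of $\Ad\sigma$. Its Satake parameters are at most $q^{2\theta}$, so prime powers and trivial zeros contribute $O(y^{-1/8})$ to the explicit formula \cite[Ch.~5]{IK}. Thus
$$\Big|\sum w_q\lambda_\varpi(q)\Big|\lesssim y^{-1/8}+\sum_\rho\frac{y^{-(1-\operatorname{Re}\rho)/2}}{(1+|\rho-1|\log y)^{100}},$$
where $\rho$ runs over the non-trivial zeros. The first result above now gives the first bound. It also gives the second, unless one of the $\varpi$ is bad.

By \eqref{density} there are $O(T^{C\vartheta})$ bad $\varpi$ of conductor $T^{O(1)}$, after enlarging $C$. A constituent of degree at least $2$ determines $\Ad\sigma$, and $\Ad\sigma$ determines $\sigma$ up to a quadratic twist \cite{Ram}. There are $O(2^{|\cP|})$ possible twists.
\end{proof}

We only apply $\cT_y$ to functions with $\|\nabla\psi\|\lesssim T^3$. By \eqref{sob}, the $\sigma$ with $|\Lambda_\sigma|>T^{10}$ then contribute $O(1/T)$ to $\|\cT_y\psi\|$, and we ignore them from now on.

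We next choose the primes at which we will take translates. Put
$$\vartheta_0=(\log\log T)^{-3/2},\qquad Q_1=(\log\log T)^{1000},\qquad Q_2=Q_1^{1000}.$$

\begin{Lemma}\label{primes}
There is a $\vartheta_0$-admissible set $\cP$ which contains $\gtrsim Q_i/\log Q_i$ primes of $(Q_i,2Q_i]$ for $i=1,2$, and satisfies
$$\sum_{p\in\cP,\ p>Q_2^{10}}\frac1p\geq c_1\log\log\log T$$
with $c_1>0$ absolute.
\end{Lemma}

\begin{proof}
The finitely many quadratic characters unramified at all good primes are not bad, by the classical zero-free region. Those ramified at exactly $j\geq1$ good primes, all at most $\sqrt{\log T}$, have conductor $O((\log T)^{j/2})$. Since $\vartheta_0\log\log T\to0$, \eqref{density} shows that at most $C_12^j$ of them are bad, with $C_1\geq1$ absolute.

Put each good prime up to $\sqrt{\log T}$ into $\cP$ independently, with probability $1/(8C_1)$. Admissibility fails with probability at most $\sum_{j\geq1} C_1(4C_1)^{-j}\leq1/3$. The other conditions hold with probability $1-o(1)$, by Chebyshev's inequality.
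\end{proof}

\section{The Delocalization Lemma}\label{delocsec}

\begin{Lemma}\label{delocL}
Fix $\kappa>0$, and let $T^\kappa\leq R\leq T^{1/2}$ and $y=R^{1/25}$. Suppose that $h\geq0$ is a function on $X$ with
$$\int h\leq1,\qquad\|\nabla\sqrt h\|\lesssim T,\qquad|Y_0h|\leq Rh,\qquad\cT_y\sqrt h\geq\tfrac12\sqrt h .$$
Then $\int_{\mathcal{E}}h\lesssim(\log T)^{-c}$ whenever $\vol(\mathcal{E})\leq R^{-0.99}$.
\end{Lemma}

Theorem~\ref{deloc} is the case $h=|\phi|^2$, $R=T^{\min(\epsilon,1/2)}$, in view of \eqref{sub}.

\begin{proof}
Write $\cT=\cT_y$. Apply Lemma~\ref{avg} with $\cP=\emptyset$ and $\vartheta=c'\log\log T/\log T$, where $c'$ is small; admissibility again follows from the classical zero-free region. We find that $|\ft_\sigma|\lesssim1$ for all $\sigma\in\mathfrak{F}(\emptyset)$, and that $|\ft_\sigma|\lesssim(\log T)^{-c}$ with $O(\sqrt{\log T})$ exceptions.

Let $|w|$ be the distance from $w\in G_\infty$ to the identity. For large $\omega$, let $k_\omega$ be the probability density proportional to $e^{-\omega|w|}$, and put $h_\omega(x)=\int h(xw)k_\omega(w)\,dw$. Then
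$$|\nabla h_\omega|\leq\omega h_\omega,\qquad|Y_0h_\omega|\leq Rh_\omega,\qquad h_{\omega'}\lesssim(\omega'/\omega)^3h_\omega\quad(\omega'\geq\omega).$$
By Minkowski's inequality, $u=\sqrt{h_\omega}$ satisfies $\cT u\geq u/2$. Therefore
\begin{equation}\label{amp}
\|\psi\|^2\leq\langle u,\psi\rangle\leq2\|\cT\psi\|\qquad\text{whenever }0\leq\psi\leq u.
\end{equation}
Put $\cL=(\log T)^{10}$, $H=R^{0.49}$ and $\omega_0=R\cL^{10}$.

\smallskip
{\em The coarse scale.} We first show that
\begin{equation}\label{coarse}
\int_{\{h_{\omega_0}>H^2\}}h\lesssim(\log T)^{-c}.
\end{equation}
Let $u=\sqrt{h_{\omega_0}}$ and $\psi=(u-H/4)_+$. Since $\log h_{\omega_0}$ is $\omega_0$-Lipschitz, the left side of \eqref{coarse} is $\lesssim\int_{\{u>H/2\}}u^2\leq4\|\psi\|^2$. Also $\|\psi\|_1\leq4/H$ and $\|\nabla\psi\|\leq\omega_0$.

Put $\nu(\sigma)=\|\psi_\sigma\|^2$. The trivial representation has $\nu\lesssim R^{-0.98}$, so its contribution to $\cT\psi$ is negligible. We have $\sum\nu(\sigma)\ft_\sigma=\langle\cT\psi,\psi\rangle\geq0$, and therefore
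$$\|\cT\psi\|^2\lesssim T^{-c}+\sum_{\sigma\in\mathfrak{F}(\emptyset)}\nu(\sigma)(\ft_\sigma)_+ .$$
By \eqref{amp}, it suffices to show that $\nu(\sigma)\lesssim R^{-0.04}$ for each exceptional $\sigma$ with $\ft_\sigma>0$.

The convexity bound for $L(s,\sigma')$ gives $\sum_ne^{-n/N}\lambda_{\sigma'}(n)\lesssim N^{1/2}(1+|\Lambda_{\sigma'}|)^{1/4+o(1)}$ for every $\sigma'\in\mathfrak{F}(\emptyset)$, where $n$ runs over products of good primes. The numbers $\langle T_n\psi,\psi\rangle$ are non-negative, so by \eqref{sob},
\begin{equation}\label{convex}
\sum_{n\leq N}\langle T_n\psi,\psi\rangle\lesssim N^{1/2}R^{1/2+o(1)}+N^{3/2}R^{-0.98}.
\end{equation}

If $\ft_\sigma>0$, then $\sum w_q(|\lambda_\sigma(q)|+\lambda_\sigma(q)^2)\geq1/2$. So for some $y_1\in[\sqrt y/2,y]$, the primes $q\in(y_1,2y_1]$ satisfy $\sum|\lambda_\sigma(q)|\gtrsim y_1^{1-\theta}/\log T$. Choose an even $j=O(1)$ with $N=(2y_1)^j\in[R^{1.4},R^{1.5}]$. With suitable signs, positivity gives
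$$\nu(\sigma)\Big(\sum|\lambda_\sigma(q)|\Big)^j\leq\Big\langle\Big(\sum\pm T_q\Big)^j\psi,\psi\Big\rangle\leq\Big\langle\Big(\sum T_q\Big)^j\psi,\psi\Big\rangle.$$
In the expansion of $(\sum T_q)^j$, the coefficient of $T_n$ is $O(y_1^{(j-i)/2})$ if $n$ has $i$ prime factors, and then $n\leq(2y_1)^i$. So the last expression is bounded by the right side of \eqref{convex}. Hence
$$\nu(\sigma)\lesssim R^{o(1)}\big(N^{\theta-1/2}R^{1/2}+N^{\theta+1/2}R^{-0.98}\big)\lesssim R^{-0.04},$$
which proves \eqref{coarse}.

\smallskip
{\em The fine scales.} Put $\ell_\omega=\log\max(h_\omega,H^2)$. We claim that
\begin{equation}\label{fine}
\int(\ell_{T^2}-\ell_{\omega_0})_+\,h\lesssim(\log T)^{1-c}.
\end{equation}
To each exceptional $\sigma$ attach the interval $[\cL^{-10}|\Lambda_\sigma|^{1/2},\cL^{10}|\Lambda_\sigma|^{1/2}]$. Their endpoints cut $[\omega_0,T^2]$ into $O(\sqrt{\log T})$ steps $[\omega,\omega']$. If $\omega'/\omega\leq\cL^{20}$, then $\ell_{\omega'}-\ell_\omega\lesssim\log\cL$ pointwise. Any longer step has interior disjoint from all the attached intervals.

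For a long step put
$$u=\sqrt{h_{\omega'}},\qquad v=\sqrt{h_\omega},\qquad\psi=(u-\cL v-H)_+ .$$
We show that $\|\cT\psi\|\lesssim(\log T)^{-c}$. The trivial representation contributes $O(y/H)$, and the non-exceptional ones contribute $O((\log T)^{-c})$. It remains to bound the norm of the exceptional part of $\psi$.

We have $\|Y_0\psi\|\lesssim\cL R$, so the $K$-types $|m|>\cL^2R$ contribute $O(1/\cL)$. On the $K$-type $m$ in $\sigma$, the operator $-\sum Y_i^2$ has eigenvalue $\Lambda_\sigma+(1-\varkappa)m^2$. For the remaining exceptional components this is either $\gtrsim(\cL^{10}\omega')^2$ or $\lesssim(\cL^{-8}\omega)^2$. Those of the first kind contribute $O(\cL^{-9})$, because $\|\nabla\psi\|\lesssim\cL\omega'$.

Let $\psi'$ be the sum of those of the second kind, and let $P$ average over $\{|w|\leq1/\omega\}$. Then $\|\psi'-P\psi'\|\lesssim\cL^{-8}\|\psi'\|$, so $\|\psi'\|^2=\langle\psi,\psi'\rangle$ gives $\|\psi'\|\lesssim\|P\psi\|+\cL^{-8}$. Comparing kernels shows that $P^2h_{\omega'}\lesssim h_\omega$. Hence $P^2\psi\leq(P^2u^2)^{1/2}\lesssim v$. On the support of $\psi$ we have $v\leq u/\cL$, and so $\|P\psi\|^2=\langle\psi,P^2\psi\rangle\lesssim1/\cL$.

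Thus $\|\psi\|^2\lesssim(\log T)^{-c}$ by \eqref{amp}. Where $\psi<u/2$ we have $\ell_{\omega'}-\ell_\omega\lesssim\log\cL$. The set where $\psi\geq u/2$ has $h_{\omega'}$-mass at most $4\|\psi\|^2$, and there $\ell_{\omega'}-\ell_\omega\lesssim\log(\omega'/\omega)$. Since $(\ell_{\omega'}-\ell_\omega)_+$ is $2\omega'$-Lipschitz, its integrals against $h$ and $h_{\omega'}$ differ by $O(1)$. We conclude that
$$\int(\ell_{\omega'}-\ell_\omega)_+\,h\lesssim\log\cL+(\log T)^{-c}\log(\omega'/\omega).$$
Summing over the steps gives \eqref{fine}.

By \eqref{coarse} and \eqref{fine}, we have $h_{T^2}\leq R^{0.005}H^2=R^{0.985}$ outside a set of $h$-mass $O((\log T)^{-c})$. Since $\|h-h_{T^2}\|_1\lesssim1/T$, the lemma follows.
\end{proof}

\section{The Gram Matrix Lemma}\label{gramsec}

We may assume $\epsilon<1/4$. Put $a=\epsilon/8$. We choose a unit vector $\Phi\in\pi^{K_f}$, a right $K$-invariant probability measure $\mu$ on a bounded subset of $G_\infty$, a covector $\xi$ with $|\xi|\lesssim T$, and a number $\Theta\leq T$.

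Write $\xi_w=\xi\circ\Ad(w^{-1})$ and $E=\Theta T^{-2a}$, and let $\fq(\zeta)=\zeta(Y_1)^2+\zeta(Y_2)^2+\varkappa\zeta(Y_0)^2$. The choice will have three properties.
\begin{itemize}
\item[(a)] $\|Y_j\Phi-i\xi(Y_j)\Phi\|\lesssim E$ for each $j$, and $|\xi_w-\xi_{w'}|\lesssim\Theta$ on the support of $\mu$.
\item[(b)] For $w\in\operatorname{supp}\mu$ and $\Lambda\in\mathbb{R}$, consider the band
$$Z(w,\Lambda)=\{w':|\fq(\xi_w-\xi_{w'})-\Lambda|\leq T^{-a}\Theta^2\}.$$
Its $T^{-a/2}$-neighborhood along $K$ has $\mu$-measure $O(T^{-a/2})$.
\item[(c)] For $b$ as in Theorem~\ref{main},
$$\int b|\phi|^2=\iint b(x)|\Phi(xw)|^2\,d\mu(w)\,dx+O(T^{-\epsilon/2}).$$
\end{itemize}

In case (L) we use a microlocal lift like Wolpert's \cite{Wol}. Let $X^\pm$ be the raising and lowering operators. Define unit vectors $\phi_m$ by $\phi_0=\phi$ and
$$X^+\phi_m=c_m\phi_{m+1},\qquad X^-\phi_{m+1}=-c_m\phi_m,\qquad c_m^2=T^2-\varkappa m(m+1).$$
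Take $N=\lfloor T^{4a}\rfloor$ and $\Phi=N^{-1/2}\sum_{0\leq m<N}\phi_m$. Let $\mu$ be Haar measure on $K$, and $\Theta=T$.

Then $X^\pm\Phi=\pm T\Phi+O(T/\sqrt N)$ and $\|Y_0\Phi\|\leq N$, which gives (a) with $\xi$ horizontal of length $T$. We have $\fq(\xi_w-\xi_{w'})=T^2(2-2\cos\alpha)$, where $\alpha$ is the angle between $w$ and $w'$, and this gives (b). Finally, $X^+(\phi_m\overline{\phi_{m+1}})=c_m(|\phi_{m+1}|^2-|\phi_m|^2)$. Integrating by parts gives $\int b(|\phi_{m+1}|^2-|\phi_m|^2)\lesssim T^{-\epsilon}$, and (c) follows.

In case (H), let $\Phi$ be $\phi$ itself, viewed on $X$, and let $\xi(Y_0)=T/2$, $\xi(Y_1)=\xi(Y_2)=0$. Let $\mu$ be normalized Haar measure on $\{w:d(wi,i)\leq r\}$, where $r=T^{-1/2+2a}$, and let $\Theta=Tr$. Then (a) holds because $\|Y_1\Phi\|^2=\|Y_2\Phi\|^2=T/2$. Property (b) holds because $\fq(\xi_w-\xi_{w'})=\frac12T^2(\cosh d(wi,w'i)-1)$, and (c) is clear.

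From now on $\cP$ is the set of Lemma~\ref{primes}, and $y=\exp((\log\log T)^3)$. Write $\pi=\pi_\cP\otimes\pi'$ with $\pi_\cP=\bigotimes_{p\in\cP}\pi_p$. Then $\Phi$ is the product of the unit spherical vector and a unit vector $\Phi'\in\pi'$.

A {\bf system} is a map $\iota:V\to\pi_\cP\otimes U$ between Hilbert spaces, with the following properties.
\begin{itemize}
\item $V$ and $U$ are finite-dimensional unitary representations of $\prod_{p\in\cP}K_p$, and $\iota$ is equivariant.
\item $d=\dim V\leq\exp(O(\sqrt{\log T}))$.
\item The $\pi_\cP$-components of $\iota(V)$ are fixed by the principal congruence subgroup of level $\prod_{p\in\cP} p^2$.
\item The operator $g=\iota^*\iota$ has $\tr g\leq d$.
\end{itemize}
Each $v\in V$ gives a $U$-valued function $\Phi^v=\iota(v)\otimes\Phi'$ on $\cX$. For $x\in\cX$ define
$$A(x):V\to L^2(\mu)\otimes U,\qquad(A(x)v)(w)=\Phi^v(xw).$$
The {\bf Gram matrix} of the system is $G(x)=A(x)^*A(x)$.

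For operator valued functions we write $\tau(F)=d^{-1}\int_\cX\tr F$ and $\langle F,F'\rangle=\tau(F'^*F)$, and $\|F\|$ is the corresponding norm. We have $T_qA=\lambda_qA$ at every good prime $q$ where the vectors of the system are spherical, and $\Pi_0G=g$ by \eqref{schur}.

\begin{Lemma}\label{gram}
Every system with $\|g\|_\op\leq y$ satisfies $\tau((G-y^5)_+)\lesssim(\log T)^{-c}$.
\end{Lemma}

\begin{proof}
Let $\Psi=d^{-1/2}(\Phi^v)_v$, where $v$ runs over an orthonormal basis, and let $h=|\Psi|^2$. By equivariance $h$ is a function on $X$, and $\int h\leq1$. The function $\Psi$ satisfies the first estimate in (a), so $\|\nabla\sqrt h\|\lesssim E$.

\smallskip
{\em A cutoff.} Put $R=T^{a/2}$ and $H=R^{0.99}$. Let $F\mapsto\widetilde F$ denote convolution along $K$ with the probability density proportional to $e^{-R|\alpha|}$. By \eqref{sub} and Minkowski's inequality, Lemma~\ref{delocL} applies to $\widetilde h$.

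Let $\gamma=\gamma_0(\widetilde h/H)$, where $\gamma_0$ decreases smoothly from $1$ to $0$ on $[3,4]$. Since $\log\widetilde h$ is $R$-Lipschitz along $K$, that lemma gives
\begin{equation}\label{cut1}
\int(1-\gamma^2)h\leq\int_{\{\widetilde h>3H\}}h\lesssim\int_{\{\widetilde h>H\}}\widetilde h\lesssim(\log T)^{-c}.
\end{equation}
Let $h'=h1_{\{\widetilde h\leq4H\}}$, so that $\gamma^2h\leq h'$. The mean of $h'$ over any $K$-arc of length $1/R$ is $O(H)$. Hence $\widetilde{h'}\lesssim H$, and by (b),
\begin{equation}\label{cut2}
\int_{Z(w,\Lambda)}h'(xw')\,d\mu(w')\lesssim R^{-0.01}.
\end{equation}
With $e=|\nabla\sqrt h|^2$ we have $|\nabla\widetilde h|^2\leq4\widetilde h\,\widetilde e$, and so
\begin{equation}\label{cut3}
\int|\nabla\gamma|^2h\lesssim H^{-1}\int h'\,\widetilde e=H^{-1}\int\widetilde{h'}\,e\lesssim E^2.
\end{equation}

Define $A'$ and $G'$ as before, with $\gamma\Phi^v$ in place of $\Phi^v$. Then $G'\leq G$, and $\tau(G-G')$ is bounded by \eqref{cut1}. So it suffices to prove the lemma for $G'$.

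\smallskip
{\em Amplification.} Let $t=y^4$. Let $\beta$ be $0$ on $[0,t]$, be $1$ on $[2t,\infty)$, and be linear in between. Put $B=A'\beta(G')$. Since $\gamma\geq\gamma^2$,
$$\langle A,B\rangle\geq\tau(G'\beta(G'))\geq\tau((G'-y^5)_+).$$
For suitable signs, $\cT^\pm=\sum w_q(\pm T_q\pm T_{q^2})$ has eigenvalue at least $1/2$ on $A$. Thus $\langle A,B\rangle\leq2\|\cT^\pm B\|$.

For operators $B_j$ and real numbers $s_j$, we have in Hilbert--Schmidt norm
$$\Big\|\sum s_jB_j\Big\|^2\leq\Big\|\sum|s_j|\,|B_j|\Big\|\cdot\Big\|\sum|s_j|\,|B_j^*|\Big\|.$$
To see this, use polar decompositions to write the sum as a row with entries $\pm|s_j|^{1/2}|B_j^*|^{1/2}u_j$ times a column with entries $|s_j|^{1/2}|B_j|^{1/2}$, and apply H\"older's inequality with Schatten $4$-norms. Writing $S=|B^*|$, we obtain
\begin{equation}\label{two}
\langle A,B\rangle^2\lesssim\big\|\cT_y|B|\big\|\cdot\|\cT_yS\|.
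\end{equation}

The operators $|B|$ and $S$ are the diagonal blocks of a function of $\left(\begin{smallmatrix}0&A'^*\\A'&0\end{smallmatrix}\right)$, namely $s\mapsto|s|\beta(s^2)$, which is $O(1)$-Lipschitz. Such functions of self-adjoint operators are $O(1)$-Lipschitz in Hilbert--Schmidt norm. In particular, by (a) and \eqref{cut3}, $|B|$ and $S$ have gradients of norm $O(T)$.

Since $|B|\leq G/\sqrt t$, we have $0\leq\Pi_0|B|\leq g/\sqrt t\leq1/y$. So Lemma~\ref{avg} shows that the first factor in \eqref{two} is $O(\log T)$.

We apply the same lemma, with $\vartheta=\vartheta_0$, to the second factor. The non-exceptional $\sigma$ contribute $O((\log T)^{-20})$. Let $\mathfrak{E}$ consist of the exceptional and the one-dimensional members of the spectrum. It has $T^{o(1)}$ elements, and $\ft_\sigma=T^{o(1)}$ on it. It therefore suffices to show that
\begin{equation}\label{exc}
\sum_{\sigma\in\mathfrak{E}}\|S_\sigma\|^2\lesssim T^{-c}.
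\end{equation}

\smallskip
{\em Spectral localization.} Let $\mathsf{D}_j$ be multiplication by $\xi_w(Y_j)$ on $L^2(\mu)$. By (a) and \eqref{cut3}, $\|Y_jA'-i\mathsf{D}_jA'\|\lesssim E$. Hence $A'(x\exp sY_j)$ is within $O(|s|E)$ of $e^{is\mathsf{D}_j}A'(x)$ in our norm. The Lipschitz property now gives
\begin{equation}\label{comm}
\|Y_jS-i[\mathsf{D}_j,S]\|\lesssim E.
\end{equation}

View $S(x)$ as a kernel $S(x)(w,w')$ with values in $\operatorname{End}U$. Fix $w,w'$, and put
$$F=S(\cdot)(w,w'),\qquad\zeta=\xi_w-\xi_{w'},\qquad F'=(Y_jF-i\zeta(Y_j)F)_j.$$
Projection to $\sigma$ commutes with the $Y_j$, so
$$\Lambda_\sigma\|F_\sigma\|^2=\fq(\zeta)\|F_\sigma\|^2+O\big(\Theta\|F_\sigma\|\|F'_\sigma\|+\|F'_\sigma\|^2\big).$$
If $w'\notin Z(w,\Lambda_\sigma)$, it follows that $\|F_\sigma\|\lesssim T^a\Theta^{-1}\|F'_\sigma\|$. By \eqref{comm}, the pairs $(w,w')$ lying outside all the bands of $\mathfrak{E}$ contribute $O(T^{2a}E^2/\Theta^2)=O(T^{-2a})$ to \eqref{exc}.

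For the other pairs we use $0\leq S\leq A'A'^*$, which gives
$$\|S(x)(w,w')\|_{HS}^2\leq d^2\,h'(xw)\,h'(xw').$$
By \eqref{cut2} they contribute $O(d\,|\mathfrak{E}|R^{-0.01})$. This proves \eqref{exc}.
\end{proof}

\section{The Bootstrap Lemma}\label{bootsec}

The threshold $y^5$ in Lemma~\ref{gram} is larger than every prime of $\cP$. We need to bring it below the primes that will be used in \S\ref{proof}.

\begin{Lemma}\label{boot}
Suppose that $\iota$ is an isometry, and that the system involves only the primes of $\cP$ larger than $Q_2^{10}$. Then for $Q=Q_1$ and for $Q=Q_2$,
$$\tau((G-Q^3)_+)\lesssim Q^{-1/200}.$$
\end{Lemma}

\begin{proof}
Write $A_k(x)=A(xk)$, and similarly for other functions. Put $\eta(s)=s\log s$. For a finite set $\Omega$ of Hecke translations, let $\bA=(A_k)_{k\in\Omega}$ be the row of translates. Let $\bG=\bA^*\bA$, and let $\bG_0=\operatorname{diag}(G_k)$. Keeping the normalization $d^{-1}$ in $\tau$, define
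$$\delta(\Omega)=\frac1{|\Omega|}\,\tau\big(\eta(\bG)-\eta(\bG_0)\big)=\frac1{|\Omega|}\,\tau\Big(\eta\Big(\sum_k\rho_k\Big)-\sum_k\eta(\rho_k)\Big),$$
where $\rho=AA^*$. Small $\delta(\Omega)$ means that the translates have nearly orthogonal ranges. Precisely, $|\Omega|\delta(\Omega)$ is the relative entropy of $\bG$ with respect to $\bG_0$, so Klein's inequality gives
\begin{equation}\label{klein}
\|\bZ\|^2\leq|\Omega|\,\delta(\Omega),\qquad\text{where }\bZ=\bG^{1/2}-\bG_0^{1/2}.
\end{equation}

We use two standard facts about positive operators $\rho_1,\dots,\rho_n$. First,
\begin{equation}\label{mix}
0\leq\tr\eta\Big(\sum\rho_k\Big)-\sum\tr\eta(\rho_k)\leq\log n\cdot\sum\tr\rho_k .
\end{equation}
Second, the middle expression is homogeneous and concave in $(\rho_k)$, by joint convexity of relative entropy \cite{Lnd}. It is therefore superadditive. If $\Omega$ and $\Omega'$ involve disjoint sets of primes, summing first over $\Omega'$ and then over $\Omega$ gives
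\begin{equation}\label{super}
\delta(\Omega\Omega')\geq\delta(\Omega)+\delta(\Omega').
\end{equation}

\smallskip
{\em Finding primes with small $\delta$.} Among the primes of $\cP\cap(Q,2Q]$, form $J\asymp Q/(L\log Q)$ disjoint groups of $L=\lfloor Q^{0.24}\rfloor$ primes. Let $\Omega_j$ be the union of the $S_q$ over the $j$-th group, or else, for all $j$, the union of the $S_{q^2}$. Put $\Omega=\Omega_1\cdots\Omega_J$. We claim that
\begin{equation}\label{budget}
\delta(\Omega)\lesssim\log y=(\log\log T)^3.
\end{equation}

The row $\bA$ comes from a system on $V\otimes\ell^2(\Omega)$, with $g=I\otimes g_1\otimes\dots\otimes g_J$. Here $g_j$ is the Gram matrix of the translates $e_k$, $k\in\Omega_j$, of the unit spherical vector. Partition $\Omega_j$ into sets of siblings in the trees, and let $\bar e_k$ be the mean of the vectors in the set containing $k$.

By the Hecke relation, $\|\bar e_k\|^2\lesssim Q^{2\theta-1}$. Inner products of the $e_k$ depend only on distances. So the differences $e_k-\bar e_k$ are orthogonal to all the means, and to the differences from other sets, and their Gram matrix is at most $1+O(1/Q)$. With normalized traces, it follows that $\tr(g_j-1)_+\lesssim Q^{2\theta-1}$. Since $\|g_j\|_\op\leq Q^3$, we get
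$$\tr g^{1.005}\leq\big(1+O(Q^{0.015+2\theta-1})\big)^J\lesssim1 .$$
Thus the eigenvalues of $g$ exceeding $y$ carry normalized trace $O(y^{-0.005})$. Applying Lemma~\ref{gram} to $\iota\,1_{[0,y]}(g)$, we conclude that
\begin{equation}\label{tailO}
|\Omega|^{-1}\tau\Big(\Big(\sum_k\rho_k-y^5\Big)_+\Big)\lesssim(\log T)^{-c}.
\end{equation}

Now write $\rho=\rho'+\rho''$, where $\rho'=\rho1_{[0,2y^5]}(\rho)$. By \eqref{mix}, $\delta(\Omega)$ is at most $\log2$ plus the corresponding expressions for $\rho'$ and $\rho''$. The one for $\rho''$ is at most $\tau(\rho'')\log|\Omega|$. This is $o(1)$ by Lemma~\ref{gram}, because $\log|\Omega|\lesssim Q$.

For $\rho'$, note that $\tau(\eta(\rho'))\geq-1$, that $\sum\rho'_k\leq\sum\rho_k$, and that $\sum\rho'_k\leq2y^5|\Omega|$. By \eqref{tailO}, the expression for $\rho'$ is therefore at most $\log(2y^5)+O(1)$. This proves \eqref{budget}.

By \eqref{super} and \eqref{budget}, there is a group $\mathcal{Q}$ such that $\Omega'=\bigcup_{\mathcal{Q}}S_q$ and $\Omega''=\bigcup_{\mathcal{Q}}S_{q^2}$ satisfy
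\begin{equation}\label{small}
\delta(\Omega'),\ \delta(\Omega'')\lesssim(\log y)/J\lesssim Q^{-3/4}.
\end{equation}
By \eqref{mix}, the average of $\delta_q=\delta(S_q)$ over $\mathcal{Q}$ is also $O(Q^{-3/4})$.

\smallskip
{\em One dyadic range.} Let $t\geq Q^3$, and put
$$P=1_{[t,2t)}(G),\qquad P^+=1_{[t/Q,\infty)}(G),\qquad m=\tau(GP).$$
We show that $m\lesssim Q^{-1/100}$. There are $O(\log y)=O(Q^{0.003})$ dyadic ranges between $Q^3$ and $2y^5$, so this and Lemma~\ref{gram} will complete the proof.

We have $P\leq G/t$, $P^+\leq QG/t$ and $\Pi_0G=I$. Treating the image of $\Pi_0$ and its complement separately, we find for $q\in\mathcal{Q}$ that
\begin{equation}\label{vert}
\|T_qP\|\lesssim\frac{Q^\theta}{\sqrt t},\qquad\|T_q^2P\|\lesssim\frac{Q^{2\theta}}{\sqrt t},\qquad\|T_qP^+\|\lesssim\frac{Q^{\theta+1/2}}{\sqrt t}.
\end{equation}
Define
$$\Sigma_q=\sum_{k\in S_q}P_k,\qquad\Pi_q=1_{[0,Q^{1/4}]}(\Sigma_q),\qquad C_q=q^{-1/2}\sum_{k\in S_q}A_kP_k\Pi_q .$$
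Let $A^-=A(1-P^+)$, and split $A=AP^++A^-$ in the relation $T_qA=\lambda_qA$. This gives
\begin{equation}\label{identity}
\lambda_q\langle A,C_q\rangle=\langle T_q(AP^+),C_q\rangle+\langle T_qA^-,C_q\rangle .
\end{equation}
We estimate the three terms, averaged over $\mathcal{Q}$.

The first term on the right equals $q^{-1}\langle\bG^{1/2}\bR^+,\bG^{1/2}\bR\rangle$. Here $\Omega=S_q$, and $\bR^+=(P^+_k)$ and $\bR=(P_k\Pi_q)$ are columns, with $\|\bR^+\|_\op^2\leq q+1$ and $\|\bR\|_\op^2\leq Q^{1/4}$. Replacing $\bG$ by $\bG_0$ gives
$$q^{-1}\sum_k\tau(G_kP_k\Pi_q)=(1+1/q)m+O(Q^{2\theta-1/4}),$$
because $\tau(\Sigma_q(1-\Pi_q))\leq Q^{-1/4}\|\Sigma_q\|^2\lesssim Q^{3/4+2\theta}/t$.

The replacement produces three error terms. By \eqref{klein},
$$|\langle\bG_0^{1/2}\bR^+,\bZ\bR\rangle|\lesssim Q(Q^{1/4}\delta_q)^{1/2},\qquad|\langle\bZ\bR^+,\bZ\bR\rangle|\lesssim Q^{13/8}\delta_q .$$
By \eqref{vert},
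$$\|\bG_0^{1/2}\bR\bR^{+*}\|^2\leq2t\,\|\Sigma_q\|\cdot\Big\|\sum_kP^+_k\Big\|\lesssim Q^{3/2+2\theta},$$
and so $|\langle\bZ\bR^+,\bG_0^{1/2}\bR\rangle|\lesssim Q(Q^{1/2+2\theta}\delta_q)^{1/2}$. Since $1/2+2\theta-3/4=-1/32$, the average of the first term on the right of \eqref{identity} is $m+O(Q^{-1/64})$.

For the left side, write $\sum_q\lambda_qC_q=\bA\bR$ with $\Omega=\Omega'$ and $\bR=(\lambda_qq^{-1/2}P_k\Pi_q)$. Then $\|\bG_0^{1/2}\bR\|^2\lesssim LQ^{2\theta}$ and $\|\bR\|_\op^2\lesssim LQ^{2\theta-3/4}$. By \eqref{klein} and \eqref{small}, the average of the left side is at most
$$L^{-1}\|\bG^{1/2}\bR\|\lesssim Q^\theta(L^{-1/2}+Q^{-1/4})\lesssim Q^{-1/100}.$$

The last term of \eqref{identity} is a sum over pairs of neighbors of $x$. The diagonal pairs vanish, since $(1-P^+)GP=0$. For the other pairs, move the base point to the neighbor carrying $A^-$. The sum over $q$ becomes $\langle A^-,\bA\bR\rangle$, now with $\Omega=\Omega''$ and
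$$\bR=\big(q^{-1}P(xk)\,\Pi_q(xk')\big)_k,$$
where $k'\in S_q$ is the midpoint of the path to $k\in S_{q^2}$.

We have $\|\bG_0^{1/2}\bR\|^2\lesssim L$. Since $\Pi_q\Sigma_q\Pi_q\leq\Sigma_q$, we also have $\bR^*\bR\leq\sum_qq^{-1}T_q^2P$. Hence, by \eqref{vert},
$$\|A^-\bR^*\|^2\leq\|G(1-P^+)\|\cdot\|\bR^*\bR\|\lesssim(t/Q)^{1/2}\cdot LQ^{2\theta-1}t^{-1/2}.$$
The polar decomposition of $\bA$, together with \eqref{klein} and \eqref{small}, now gives
$$|\langle A^-,\bA\bR\rangle|\leq\|\bG_0^{1/2}\bR\|+\|\bZ\|\,\|A^-\bR^*\|\lesssim L^{1/2}+LQ^{-1/64}.$$
Combining the three estimates, we get $m\lesssim Q^{-1/100}$.
\end{proof}

\section{Proof of the Main Result}\label{proof}

{\em Proof of Theorem~\ref{main}:} We build isometric systems one prime at a time, using the primes $p\in\cP$ with $p>Q_2^{10}$.

Let $n=p+1$. Let $f_o\in\pi_p$ be the unit spherical vector and $f_k$, $k\in S_p$, its translates. Then $\sum f_k=\lambda_p\sqrt p\,f_o$. Put $l=\lambda_p^2p/n$.
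\begin{itemize}
\item If $l\leq1$, let $U_p=\mathbb{C}$, $e_k=f_k$ and $e_o=f_o$. Put $l'=l$ and $\alpha=1$.
\item If $l>1$, let $U_p=\mathbb{C}\oplus\ell^2(S_p)$ and $e_k=f_k\otimes(l^{-1/2},(1-1/l)^{1/2}\delta_k)$. Let $e_o$ be the unit vector proportional to $\sum e_k$. Put $l'=2-1/l$ and $\alpha=1/l'$.
\end{itemize}
The second construction is what allows us to dispense with the Ramanujan conjecture. In both cases
$$\sum_k e_k=\pm\sqrt{nl'}\,e_o,\qquad0\leq l'\leq2,\qquad\tfrac12\leq\alpha\leq1 .$$
Since $K_p$ is doubly transitive on $S_p$, the Gram matrix of the $e_k$ has eigenvalue $l'$ on the constant vector, and eigenvalue $s=(n-l')/(n-1)$ on its complement. So $e_o$ and the $e_k$ span a $K_p$-stable space $V_p$ of dimension $n$. Our systems are the tensor products of the $V_p$.

For such a system $V$, put $F=(G+I)/2$ and
$$\mathcal{I}(V)=-\tau(\log F)=\tau(F-1-\log F)\in[0,\log2].$$
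We claim that, for a prime $p$ not yet used,
\begin{equation}\label{growth}
\mathcal{I}(V\otimes V_p)\geq\Big(1+\frac1{8n}\Big)\mathcal{I}(V)-O\Big(\frac{Q_1^{-1/200}}{n}\Big).
\end{equation}

Let $\mathbf{F}(x)$ be the matrix $F$ of $V\otimes V_p$. Its compression to $V\otimes e_k$ is $F_k=F(xk)$. By the Hecke relation, its compression to $V\otimes e_o$ is
$$F_o=\alpha F+(1-\alpha)\bar F,\qquad\text{where }\bar F=\frac1n\sum_kF_k .$$
Consider the operator
$$\mathbf{M}=\frac1s\sum_kF_k^{-1}\otimes e_ke_k^*+\Big(F_o^{-1}-\frac{l'}s\bar F^{-1}\Big)\otimes e_oe_o^* .$$
The map $\delta_k\mapsto s^{-1/2}e_k$ is an isometry from the complement of the constant vector onto $e_o^\perp$, and it sends the unit constant vector to $\pm\sqrt{l'/s}\,e_o$. So the block of $\mathbf{M}$ on $V\otimes e_o^\perp$ is the corresponding block of $\operatorname{diag}(F_k)^{-1}$.

By the formula for the inverse of a block matrix, this block has determinant $\det\bar F/\prod_k\det F_k$, and its Schur complement in $\mathbf{M}$ is $F_o^{-1}$. In particular $\mathbf{M}>0$. Since $(n-l')/s=n-1$,
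$$\tr(\mathbf{M}\mathbf{F})-nd=\frac{l'}s\big(d-\tr\bar F^{-1}F_o\big).$$
The inequality $\log\det(\mathbf{M}\mathbf{F})\leq\tr(\mathbf{M}\mathbf{F})-nd$ therefore reads
$$\log\det\mathbf{F}\leq\sum_k\log\det F_k+\log\det F_o-\log\det\bar F+\frac{l'\alpha}s\big(d-\tr\bar F^{-1}F\big).$$
Integrating over $\cX$, we get
\begin{equation}\label{det}
n\mathcal{I}(V\otimes V_p)\geq n\mathcal{I}(V)-\tau(\log F_o)+\tau(\log\bar F)-\frac{l'\alpha}s\big(1-\tau(\bar F^{-1}F)\big).
\end{equation}

To estimate the last three terms, split $F=\min(F,Q_2^3)+(F-Q_2^3)_+$. We have $\Pi_0F=I$, and averaging over $S_p$ has norm $O(p^{\theta-1/2})$ on the kernel of $\Pi_0$. So Lemma~\ref{boot} gives
$$\tau(|\bar F-I|)\lesssim Q_2^{-1/200}+p^{\theta-1/2}Q_2^{3/2}\lesssim Q_1^{-5}.$$
All our matrices are at least $1/2$. Hence $\tau(\log\bar F)=O(Q_1^{-5})$, and a second application of Lemma~\ref{boot} gives
$$\tau(\bar F^{-1}F)\geq\tau\big(\bar F^{-1}\min(F,Q_1^3)\big)\geq1-O(Q_1^{-1/200})-O(Q_1^{3-5}).$$
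Finally, the function $e(u)=u-\log(1+u)$ satisfies $e(\alpha u)\geq e(u)/8$ for $u\geq-1/2$. Therefore
$$-\tau(\log F_o)\geq-\tau\big(\log(\alpha F+1-\alpha)\big)-O(Q_1^{-5})\geq\tfrac18\mathcal{I}(V)-O(Q_1^{-5}).$$
Substituting in \eqref{det} proves \eqref{growth}.

Start from $V=\mathbb{C}$, the span of the spherical vector, and apply \eqref{growth} at each prime in turn. For a large constant $C$, the quantity $\mathcal{I}-CQ_1^{-1/200}$, if it is initially positive, is multiplied by at least $1+1/(8(p+1))$ at each step. It never exceeds $\log2$. By Lemma~\ref{primes},
$$\mathcal{I}(\mathbb{C})\lesssim(\log\log T)^{-2c_0}$$
for an absolute $c_0>0$.

For $V=\mathbb{C}$ we have $G(x)=\int|\Phi(xw)|^2\,d\mu(w)$. Since $F-1-\log F\geq(\sqrt F-1)^2$, the Cauchy--Schwarz inequality gives
$$\int_X|G-1|\lesssim\mathcal{I}(\mathbb{C})^{1/2}\lesssim(\log\log T)^{-c_0}.$$
Theorem~\ref{main} now follows from property (c) of \S\ref{gramsec}. \qed

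\end{document}
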